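\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{coro}{Corollary}

\def\N{{\mathbb N}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\cS{{\mathcal S}}
\def\dd{{\mathfrak d}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{Differential transcendence and independence of theta series
of forms of higher degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent
{\bf Abstract.}
We prove that the theta series of a positive definite integral form, in any
number of variables and with arbitrary singularities, satisfies an algebraic
differential equation only when the form is quadratic. We then consider
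nonsingular forms of a fixed degree $d\geq 3$, summed over lattice cosets in
rational cones, and show that the series attached to inequivalent
indecomposable forms are algebraically independent together with all their
derivatives. For nonsingular definite forms of degree $d$ this determines all
algebraic and differential relations among the theta series with rational
characteristics. The proofs use Poisson summation and the Galois theory of the
critical values of $\xi\cdot y-F(y)$. For singular forms they also use theorems
of Kashiwara and Holmgren.

\bigskip
\noindent
{\small\bf Mathematics Subject Classifications: 11E76, 11J91, 12H05, 11P21}

\section{Introduction}

We write $\N_0$ for the set of non-negative integers and put
$e(z)=\exp(2\pi i z)$. A {\it form} is a homogeneous polynomial with rational
coefficients, and a {\it lattice} is a free subgroup of rank $n$ of $\Q^n$.
Every $q$-series below lies in $\C[[q^{1/N}]]$ for some $N$, and
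$\delta=q\,d/dq$.

A family of series $(a_i)$ is {\it differentially independent} if all the
$\delta^ja_i$ $(j\in\N_0)$ are algebraically independent over $\C(q)$. A single
series with this property is {\it differentially transcendental}; otherwise it
is {\it differentially algebraic}. One may replace $\C(q)$ by $\C$ in these
definitions. Indeed, a relation among $r$ series over $\C(q)$ forces their
derivatives of order at most $J$ to generate a field of transcendence degree at
most $(r-1)J+O(1)$ over $\C$.

The theta series of a positive definite form $F\in\Z[x_1,\dots,x_n]$ of degree
$d\geq2$ is
\begin{equation}\label{theta}
\theta_F:=\sum_{x\in\Z^n}q^{F(x)}=\sum_{m\geq 0}r_F(m)q^m ,
\end{equation}
where $r_F(m)$ is the number of representations of $m$ by $F$. For $d=2$ this
is a modular form. Jacobi \cite{Ja} found an algebraic differential equation of
order three for $\sum q^{m^2}$, and every modular form satisfies an equation of
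this kind \cite[\S5]{Za}. Theta series of quadratic forms are also connected by
many polynomial identities, such as
$\vartheta_3^4=\vartheta_2^4+\vartheta_4^4$ and the modular equations. The
transcendence degrees of the resulting differential fields were determined by
Mahler \cite{Ma} and, for Siegel modular forms, by Bertrand and Zudilin
\cite{BZ}.

The problem treated here is whether any of this structure survives for
$d\geq 3$. Its simplest instance is the well-known question whether
$\sum_{m\geq0}q^{m^3}$, or more generally $\sum_{m\geq 0}q^{m^d}$, is
differentially algebraic (see \cite{LR}, \cite{Pak}). The gap theorem of
Lipshitz and Rubel \cite{LR} applies to exponents such as $2^m$, but not to
exponents of polynomial growth, and we know of no published answer. In many
variables the series \eqref{theta} need not have any gaps, so the problem is
outside the scope of gap theorems. As for relations between different forms,
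the closest result that we know is that of Fouvry and Koymans
\cite[Theorem 1.8]{FK}: two integral binary forms of degree $d\geq3$ and
non-zero discriminant which take the same values with the same multiplicities
are equivalent.

We give two answers, both valid in any number of variables.
Theorem \ref{th1}, stated in Section \ref{sec2}, says that {\it $\theta_F$ is
differentially algebraic only if $d=2$}. Theorem \ref{th2}, stated in Section
\ref{sec3}, is an independence theorem for nonsingular forms of any degree
$d\geq3$, summed over cones. It contains the question just mentioned as the
case of one form in one variable. It also implies that {\it the theta series of
nonsingular definite forms of degree $d$ satisfy no identities except those
which come from linearity, changes of variables and direct sums}.

As in the classical theory of lattice points in convex bodies \cite{Hl}, we use
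Poisson summation and stationary phase. They produce oscillating terms whose
frequencies are the critical values of $\xi\cdot y-F(y)$, with $\xi$ in a
lattice. The main difficulty is that many $\xi$ can give the same frequency,
and their contributions might cancel. We exclude this by using the Galois
conjugates of the frequency. The necessary algebra is prepared in Section
\ref{sec4}, and Theorem \ref{th1} is proved in Section \ref{sec5}. In Section
\ref{sec6} we show that a nonsingular form is determined by a general set of
critical values. We deduce Theorem \ref{th2} and its corollaries in Section
\ref{sec7}, and give examples in Section \ref{sec8}.

\section{Differential equations for $\theta_F$}\label{sec2}

Our first main result makes no assumption on the complex singularities of $F$
or on the convexity of the body $F\leq1$.

\begin{theorem}\label{th1}
Let $n\geq1$, and let $F\in\Z[x_1,\dots,x_n]$ be a positive definite form of
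degree $d\geq 2$. Then $\theta_F$ is differentially algebraic if and only if
$d=2$.
\end{theorem}

Taking for $F$ a power of a quadratic form, we obtain:

\begin{coro}\label{cor1}
Let $Q$ be a positive definite integral quadratic form and let $k\geq2$ be an
integer. Then $\sum_{m\geq0}r_Q(m)q^{m^k}$ is differentially transcendental.
\end{coro}

For instance, the lattice $E_8$ shows that $\sum_{m\geq1}\sigma_3(m)q^{m^k}$
is differentially transcendental for every $k\geq2$.

\section{Relations among theta series of nonsingular forms}\label{sec3}

Fix $d\geq3$, and let $F$ be a form of degree $d$ in $n\geq 1$ variables. We
use the following terminology.
\begin{enumerate}
\item $F$ is {\it nonsingular} if $\nabla F$ has no zero in
$\C^n\setminus\{0\}$.
\item The forms $F\circ A$ with $A\in\GL_n(\Q)$ are {\it equivalent} to $F$.
We put $\Aut(F)=\{A\in\GL_n(\Q)\mid F\circ A=F\}$. This group is finite when
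$F$ is nonsingular (see Section \ref{sec6}).
\item $(F\oplus F')(x,x')=F(x)+F'(x')$. A form is {\it indecomposable} if it is
not equivalent to such a direct sum.
\item $\cS(F)$ is the complex vector space of functions on $\Q^n$ spanned by
the characteristic functions of the sets $C\cap(a+\Lambda)$. Here $\Lambda$ is
a lattice, $a\in\Q^n$, and $C$ is a closed convex cone, generated by finitely
many rational vectors, such that $F>0$ on $C\setminus\{0\}$.
\item $\cS_0(F)\subset\cS(F)$ is the subspace of functions supported in a
finite union of hyperplanes.
\end{enumerate}
For $f\in\cS(F)$ define
$$\theta(F,f):=\sum_{x\in\Q^n}f(x)q^{F(x)}.$$
For $\lambda\in\C$ and $A\in\GL_n(\Q)$ we have the evident identities
\begin{equation}\label{evident}
\begin{gathered}
\theta(F,f_1+\lambda f_2)=\theta(F,f_1)+\lambda\theta(F,f_2),\qquad
\theta(F\circ A,f\circ A)=\theta(F,f),\\
\theta(F\oplus F',f\otimes f')=\theta(F,f)\,\theta(F',f').
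\end{gathered}
\end{equation}
In particular, for nonsingular $F$, averaging $f$ over $\Aut(F)$ does not
change $\theta(F,f)$. Our second main result is the following.

\begin{theorem}\label{th2}
Let $F_1,\dots,F_r$ be nonsingular, indecomposable, pairwise inequivalent forms
of degree $d\geq3$, in any numbers of variables. For each $i$, let
$B_i\subset\cS(F_i)$ be a set of $\Aut(F_i)$-invariant functions which is
linearly independent modulo $\cS_0(F_i)$. Then the series
$$\theta(F_i,f)\qquad(1\leq i\leq r,\ f\in B_i)$$
are differentially independent.
\end{theorem}

\begin{coro}\label{cor2}
Let $F_1,\dots,F_r$ be as in Theorem \ref{th2}. Suppose that $F_i$ has $n_i$
variables and is positive on $[0,\infty)^{n_i}\setminus\{0\}$. Then the series
$\sum_{x\in\N_0^{n_i}}q^{F_i(x)}$ $(1\leq i\leq r)$ are differentially
independent.
\end{coro}

Call $f$ {\it periodic} if it is a finite linear combination of characteristic
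functions of lattice cosets. If $F$ is positive definite, periodic functions
belong to $\cS(F)$. They give the analogues of the theta constants with
rational characteristics.

\begin{coro}\label{cor3}
Let $d\geq4$ be even. Consider all the series $\theta(F,f)$ in which $F$ is a
nonsingular positive definite form of degree $d$ and $f$ is periodic.
\begin{enumerate}
\item A family of these series in which every $F$ is indecomposable is
differentially independent as soon as it is linearly independent over $\C$.
\item The identities \eqref{evident} generate the ideal of all polynomial
relations among these series. The $\C$-algebra which the series generate is a
polynomial ring in a differentially independent family.
\end{enumerate}
\end{coro}

{\bf Remark:} Singular forms can satisfy further relations (Example 3). We do
not treat relations between forms of different degrees, or singular forms
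summed over proper cones.

\section{Three lemmas on critical values}\label{sec4}

In this section $F$ is a form of degree $d\geq3$ in $n$ variables which is
positive definite or nonsingular. For $\xi\in\C^n$ put
$$\varphi_\xi(y)=\varphi^F_\xi(y):=\xi\cdot y-F(y).$$
Its critical points are the solutions of $\nabla F(y)=\xi$. At such a point,
Euler's identity gives
\begin{equation}\label{euler}
\xi\cdot y=dF(y),\qquad \varphi_\xi(y)=(d-1)F(y).
\end{equation}
The map $\nabla F:\C^n\to\C^n$ is dominant. If $F$ is nonsingular, it is a
finite map. If $F$ is positive definite, its image contains $\R^n$, because the
maximum
$$F^*(\xi):=\max_{y\in\R^n}\varphi_\xi(y)\qquad(\xi\in\R^n)$$
is attained. The function $F^*$ is convex, hence continuous.

\begin{lemma}\label{lem1}
There is a polynomial $\Delta_F\in\Q[\xi,s]$, of degree $M\geq d-1$ in $s$,
with the following properties.
\begin{enumerate}
\item $\Delta_F(\nabla F(y),(d-1)F(y))=0$, and $\Delta_F$ is irreducible in
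$L(\xi)[s]$ for every number field $L$.
\item There are $g\in\Q[\xi]\setminus\{0\}$ and $R\in\Q[\xi,s]^n$ such that
$$g(\nabla F(y))\,y=R(\nabla F(y),(d-1)F(y)).$$
\item If $F$ is nonsingular, then $M=(d-1)^n$, and for every $\xi\in\C^n$ we
have $\Delta_F(\xi,s)=\prod_y(s-\varphi_\xi(y))$. The product is over the
complex critical points of $\varphi_\xi$, counted with multiplicity.
\end{enumerate}
\end{lemma}

{\bf Proof of Lemma \ref{lem1}:}
Identify $\xi_i$ with $\partial_iF\in\Q(y)$. Since $\nabla F$ is dominant, the
$\xi_i$ are algebraically independent and $\Q(y)/\Q(\xi)$ is a finite
extension. Let $M$ be its degree, and put $c=\xi\cdot y-F(y)=(d-1)F(y)$. The
derivations $\partial/\partial\xi_i$ extend uniquely to $\Q(y)$ and preserve
every intermediate field. The chain rule gives $\partial c/\partial\xi_i=y_i$.
Hence $\Q(y)=\Q(\xi)[c]$, which proves point 2.

Let $\Delta_F$ be the minimal polynomial of $c$ with denominators cleared. For
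a number field $L$ we have $L(y)=L(\xi)[c]$ and $[L(y):L(\xi)]=M$. This proves
point 1. If $L$ contains all $\zeta$ with $\zeta^{d-1}=1$, the substitutions
$y\mapsto\zeta y$ are automorphisms of $L(y)/L(\xi)$. Thus $M\geq d-1$.

If $F$ is nonsingular, its partial derivatives form a regular sequence, so
$\Q[y]$ is a free $\Q[\xi]$-module of rank $(d-1)^n$. We may then take for
$\Delta_F$ the characteristic polynomial of multiplication by $c$. Specializing
$\xi$ gives point 3. \qed

\begin{lemma}\label{lem2}
Let $L$ be a number field, $U\subset\R^n$ a non-empty open cone, $a+\Lambda$ a
lattice coset in $\Q^n$, and $Z\subsetneq\C^n$ an algebraic subset. There is
$\xi\in U\cap(a+\Lambda)$, $\xi\notin Z$, such that $\Delta_F(\xi,s)$ has
degree $M$ and is irreducible over $L$.
\end{lemma}

{\bf Proof of Lemma \ref{lem2}:}
This is Hilbert's irreducibility theorem. The $\xi\in\Q^n$ which lie in $Z$, or
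for which $\Delta_F(\xi,s)$ has smaller degree or is reducible over $L$, form a
thin subset of $\Q^n$ \cite[\S\S3.2--3.3]{Se}. By a theorem of S.~D.~Cohen
\cite[\S3.4]{Se}, a thin set contains $o(X^n)$ points of $a+\Lambda$ of norm at
most $X$. The cone $U$ contains $\gg X^n$ such points. \qed

\begin{lemma}\label{lem3}
Every complex critical value of a polynomial in $\Q[y_1,\dots,y_k]$ of degree
at most $d$ is an algebraic number of degree at most $(d-1)^k$.
\end{lemma}

{\bf Proof of Lemma \ref{lem3}:}
By B\'ezout's inequality \cite[Example 8.3.1]{Fu}, the critical locus has at
most $(d-1)^k$ irreducible components. The polynomial is constant on each of
them, and the automorphisms of $\C$ permute its critical values. \qed

\section{Proof of Theorem \ref{th1}}\label{sec5}

If $d=2$, then $\theta_F^2$ is a modular form of weight $n$, so $\theta_F$ is
differentially algebraic \cite[\S5]{Za}. In the rest of this section $d\geq4$
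is even.

\subsection{A ring of formal expansions}

Let $\mathcal A$ be the ring of formal sums
$\sum_\alpha p_\alpha(\log T)T^\alpha$, where the $p_\alpha$ are complex
polynomials and $\alpha$ runs through a set of rational numbers which is
bounded above and has a common denominator. The {\it leading term} of a
non-zero element is its non-zero term with largest $\alpha$. Let $\mathcal R$
be the ring of formal sums
$$Y=\sum_{c\geq0}e(cT)A_c\qquad(A_c\in\mathcal A)$$
in which each bounded interval contains only finitely many $c$ with
$A_c\neq0$. We call these $c$ the {\it frequencies} of $Y$. Comparing lowest
frequencies and leading terms shows that $\mathcal R$ is an integral domain. It
carries the derivation
$$\dd:=\frac{T^d}{2\pi i(d-1)}\,\frac{d}{dT}.$$

The next lemma is a version of Ostrowski's theorem on Dirichlet series
\cite{Os}.

\begin{lemma}\label{lem4}
Let $Y\in\mathcal R$ satisfy $P(Y,\dd Y,\dots,\dd^rY)=0$ for a non-zero
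$P\in\C[X_0,\dots,X_r]$. Then the frequencies of $Y$ span a finite-dimensional
$\Q$-vector space.
\end{lemma}

{\bf Proof of Lemma \ref{lem4}:}
Take $P$ of least total degree. Then the elements
$P_j=(\partial P/\partial X_j)(Y,\dots,\dd^rY)$ are not all zero. Every
$\Q$-linear map $\ell:\R\to\Q$ defines a derivation
$D_\ell:\sum e(cT)A_c\mapsto\sum\ell(c)e(cT)A_c$ of $\mathcal R$ which commutes
with $\dd$. Hence
\begin{equation}\label{linearized}
\sum_{j=0}^rP_j\,\dd^j(D_\ell Y)=0.
\end{equation}

Suppose that the span is infinite-dimensional. Then there are frequencies
$0<c_0<\dots<c_r$ such that no $c_k$ lies in the span of the smaller
frequencies of $Y$. Choose $\ell_k$ which vanishes on those smaller frequencies
and has $\ell_k(c_k)=1$. The part of lowest frequency of $Y_k=D_{\ell_k}Y$ is
$e(c_kT)A_{c_k}$. By \eqref{linearized},
$\det(\dd^jY_k)_{0\leq j,k\leq r}=0$.

Let $a_k$ be the leading term of $A_{c_k}$. The coefficient of $e(c_kT)$ in
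$\dd^jY_k$ has leading term $(c_kT^d/(d-1))^ja_k$. So the coefficient of
$e((c_0+\dots+c_r)T)$ in the determinant has leading term
$$a_0\cdots a_r\prod_{j<k}\frac{(c_k-c_j)T^d}{d-1}\neq0.$$
This is a contradiction. \qed

\medskip
Let $Y\in\mathcal R$ have finitely many frequencies. A function $S(T)$
{\it has the expansion} $Y$ if, for every $k$, it differs from the sum of the
terms of $Y$ with $\alpha\geq-k$ by $O(T^{-k})$ as $T\to+\infty$. The expansion
is unique, because a non-zero trigonometric polynomial does not tend to zero.

Let $G$ be a positive definite integral form of degree $d$ in $n$ variables,
and let $\xi\in\Z^n$. The real critical set of $\varphi^G_\xi$ is compact, and
its real critical values are non-negative by \eqref{euler}. We use the
expansion theorem for oscillatory integrals with analytic phase
\cite[Theorem 6.3]{AGV}. It states that for $\psi\in C_c^\infty(\R^n)$ there is
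an expansion, in the above sense,
\begin{equation}\label{osc}
\int\psi(y)\,e(T\varphi^G_\xi(y))\,dy\ \sim\
\sum_c e(cT)\sum_{\alpha,j}u^{\xi}_{c,\alpha,j}(\psi)\,T^\alpha(\log T)^j ,
\end{equation}
where $u^{\xi}_{c,\alpha,j}$ is a distribution supported in the set of real
critical points with critical value $c$.

For $W\in\C[y]$, let $E_\xi(G,W)$ be the expansion of
$T^n\int W(Ty)\psi(y)e(T\varphi^G_\xi(y))\,dy$, where $\psi=1$ near the real
critical set. It does not depend on $\psi$. By \eqref{euler}, only finitely
many $\xi$ have a real critical value below a given bound, so
$\sum_{\xi\in\Z^n}E_\xi(G,W)$ belongs to $\mathcal R$.

Let $\mathcal B$ be the span of $1$ and of all series
$\sum_{x\in\Z^n}W(x)q^{G(x)}$, for all such $n$, $G$ and $W$. It is a ring and
is stable under $\delta$.

\begin{prop}\label{prop1}
There is a $\C$-algebra homomorphism $E:\mathcal B\to\mathcal R$ such that
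$E(\delta a)=\dd E(a)$ and
\begin{equation}\label{defE}
E\Big(\sum_{x\in\Z^n}W(x)q^{G(x)}\Big)=\sum_{\xi\in\Z^n}E_\xi(G,W).
\end{equation}
\end{prop}

{\bf Proof of Proposition \ref{prop1}:}
For $a=\sum a_mq^m\in\mathcal B$ and $\chi\in C_c^\infty(\R)$ put
$$S(a,\chi;T)=\sum_m a_m\,\chi\big((d-1)mT^{-d}\big)\,e\big(-mT^{1-d}\big).$$
If $a$ is the series in \eqref{defE}, Poisson summation gives
$$S(a,\chi;T)=\sum_{\xi\in\Z^n}T^n\int W(Ty)\,\chi\big((d-1)G(y)\big)\,
e(T\varphi^G_\xi(y))\,dy.$$
Outside a finite set of $\xi$ we have $|\nabla\varphi^G_\xi|\geq|\xi|/2>0$ on
the support of the integrand. Integration by parts shows that these $\xi$
contribute $O(T^{-k})$ in total, for every $k$. We apply \eqref{osc} to the
other $\xi$, and find that $S(a,\chi;T)$ has an expansion.

Let $b>0$. If $\chi=1$ near $[0,b]$, then by \eqref{euler} the terms of this
expansion with frequency at most $b$ are those of the right-hand side of
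\eqref{defE}. If $\chi=0$ near $[0,b]$, these terms vanish. Now $S(a,\chi;T)$
depends only on the coefficients $a_m$, and does so linearly. Therefore
\eqref{defE} and $E(1)=1$ define a linear map on $\mathcal B$.

Fubini's theorem gives
$E_{(\xi,\xi')}(G\oplus G',W\otimes W')=E_\xi(G,W)E_{\xi'}(G',W')$, so $E$ is
multiplicative. Finally, with $\chi_1(s)=s\chi'(s)$, we have
$$\frac{d}{dT}S(a,\chi;T)=2\pi i(d-1)T^{-d}S(\delta a,\chi;T)
-d\,T^{-1}S(a,\chi_1;T).$$
The second derivative of $S(a,\chi;T)$ has polynomial growth, so its expansion
may be differentiated term by term (apply Landau's interpolation inequality to
the remainders). Taking $\chi=1$ near $[0,b]$ and letting $b\to\infty$, we
obtain $E(\delta a)=\dd E(a)$. \qed

\subsection{A key proposition}

Let $F$ be as in Theorem \ref{th1}, and let $\Delta_F$, $M$, $g$, $R$ be as in
Lemma \ref{lem1}. We say that $c$ is {\it active for} $\xi'\in\Z^n$ if one of
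the distributions $u^{\xi'}_{c,\alpha,j}$ in \eqref{osc}, with $G=F$, is
non-zero. Every active value is a root of $\Delta_F(\xi',s)$. When $F$ is
singular, this polynomial may vanish identically. The next lemma provides a
substitute.

\begin{lemma}\label{lem5}
For every $\xi'\in\Z^n$ there is a non-zero polynomial in $\Q[s]$, of degree at
most $M$, which vanishes at $F^*(\xi')$ and at every $c$ which is active for
$\xi'$.
\end{lemma}

We need two known theorems.
\begin{itemize}
\item[(K)] (Kashiwara \cite[Theorem 5.3]{Ka}.) Let $f$ be a non-constant
polynomial and $f(z)=0$. Near $z$, the characteristic variety of the
$\mathcal D$-module $\mathcal D[s]f^s$ is the closure $W_f$ of
$\{(y,\sigma\nabla f(y))\mid f(y)\neq0,\ \sigma\in\C\}$. The characteristic
variety of the submodule $\mathcal Df^s$ is therefore contained in $W_f$. In
other words, if $(z,\eta)\notin W_f$, there is a differential operator $P$ with
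holomorphic coefficients near $z$, independent of $s$, such that $Pf^s=0$ and
the principal symbol of $P$ is non-zero at $(z,\eta)$.
\item[(H)] (Holmgren; see \cite[Theorem 8.6.5]{Ho}.) Let $u$ be a distribution
with $Pu=0$ near $z\in\R^n$, where $P$ has analytic coefficients. Let
$\eta\in\R^n\setminus\{0\}$. If $z\in\supp u$ and $\eta\cdot y\leq\eta\cdot z$
on $\supp u$, then the principal symbol of $P$ vanishes at $(z,\eta)$.
\end{itemize}

{\bf Proof of Lemma \ref{lem5}:}
Write $\Delta_F(\xi'+\eta,s)=\sum_{j\geq k}\Delta_j(\eta,s)$, where $\Delta_j$
is homogeneous of degree $j$ in $\eta$ and $\Delta_k\neq0$. Let $c$ be
$F^*(\xi')$ or an active value, and let $\eta\in\R^n\setminus\{0\}$. We shall
find $y_m\in\C^n$ and $\varepsilon_m\in\C\setminus\{0\}$ with
\begin{equation}\label{seq}
\varepsilon_m\to0,\qquad
\frac{\nabla F(y_m)-\xi'}{\varepsilon_m}\to\eta,\qquad (d-1)F(y_m)\to c.
\end{equation}
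Dividing the identity $\Delta_F(\nabla F(y_m),(d-1)F(y_m))=0$ by
$\varepsilon_m^k$ and passing to the limit then gives $\Delta_k(\eta,c)=0$.
Since $\eta$ is arbitrary, any non-zero coefficient of $\Delta_k$, regarded as
a polynomial in $\eta$, has the required properties.

If $c=F^*(\xi')$, take $\varepsilon_m=1/m$ and let $y_m$ maximize
$\varphi_{\xi'+\eta/m}$. Then \eqref{seq} follows from \eqref{euler} and the
continuity of $F^*$.

Now let $c$ be active. Put $f=\varphi_{\xi'}-c$ and choose
$u=u^{\xi'}_{c,\alpha,j}\neq0$. The support of $u$ is compact, so $\eta\cdot y$
attains its maximum on it at some point $z$. We have $f(z)=0$ and
$\nabla f(z)=0$.

Suppose that $(z,\eta)\notin W_f$, and take $P$ as in (K). Then $P$ annihilates
$f^m$ for every $m\in\N_0$, and hence annihilates $e(Tf)$. So
$\int(P^t\psi)\,e(T\varphi_{\xi'})\,dy=0$ for all $T$ and all $\psi$ supported
near $z$. The uniqueness of the expansion \eqref{osc} gives $Pu=0$ near $z$,
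which contradicts (H).

Thus there are $y_m\to z$ and $\sigma_m\in\C$ with
$\sigma_m(\xi'-\nabla F(y_m))\to\eta$. Since $\nabla F(z)=\xi'$ and
$\eta\neq0$, we have $\sigma_m\to\infty$. Then \eqref{seq} holds with
$\varepsilon_m=-1/\sigma_m$. \qed

\begin{prop}\label{prop2}
Let $\xi\in\Z^n$ be such that $g(\xi)\neq0$ and $\Delta_F(\xi,s)$ is
irreducible of degree $M$ over $\Q$. Then $F^*(\xi)$ is a frequency of
$E(\theta_F)$.
\end{prop}

{\bf Proof of Proposition \ref{prop2}:}
Put $c=F^*(\xi)$, and let $y_0\in\R^n$ maximize $\varphi_\xi$. By Lemma
\ref{lem1}, $c$ has degree $M$ over $\Q$, and $y_0=R(\xi,c)/g(\xi)$ has
coordinates in $\Q(c)$. For every real embedding $\iota$ of $\Q(c)$ we get
$\iota(c)=\varphi_\xi(\iota(y_0))\leq c$. So $c$ is the largest of its real
conjugates.

Suppose that $c$ is active for some $\xi'\in\Z^n$. The polynomial of Lemma
\ref{lem5} is then a constant multiple of the minimal polynomial of $c$. Hence
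$F^*(\xi')$ is a real conjugate of $c$, and $F^*(\xi')\leq c$. On the other
hand, $\varphi_{\xi'}$ takes the value $c$ at a real point. Therefore
$F^*(\xi')=c$. This shows that only global maxima contribute to the frequency
$c$.

Let $\Xi$ be the finite set of $\xi'\in\Z^n$ with $F^*(\xi')=c$. It contains
$\xi$. Choose $\chi\in C_c^\infty(\R)$ with $\chi\geq0$ and $\chi=1$ near $c$,
whose support contains no other critical value of any $\varphi_{\xi'}$ with
$\xi'\in\Xi$. Put
$$I(T)=\sum_{\xi'\in\Xi}\int\chi(\varphi_{\xi'}(y))\,
e(T\varphi_{\xi'}(y))\,dy=\int e(Ts)\,d\nu(s).$$
Here $\nu$ is a finite positive measure supported in $(-\infty,c]$. The
expansion of $T^nI(T)$ is exactly the part of $E(\theta_F)$ of frequency $c$.

Suppose that this part is zero. Then $I(T)$ decreases faster than any power of
$|T|$ as $T\to+\infty$, and also as $T\to-\infty$, since
$I(-T)=\overline{I(T)}$. So $\nu$ has a smooth density. This density vanishes
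on $(c,\infty)$, and hence $\nu([c-\varepsilon,c])=O(\varepsilon^k)$ for every
$k$. But $\varphi_\xi\geq c-\varepsilon$ on a ball of radius
$\gg\varepsilon^{1/2}$ about $y_0$, so
$\nu([c-\varepsilon,c])\gg\varepsilon^{n/2}$. This is a contradiction. \qed

\subsection{End of the proof}

Suppose that $\theta_F$ is differentially algebraic. By Proposition
\ref{prop1} and Lemma \ref{lem4}, the frequencies of $E(\theta_F)$ span a
finite-dimensional $\Q$-vector space. They are algebraic by Lemma \ref{lem3},
so they all lie in one number field $L$.

By Lemma \ref{lem2} there is $\xi\in\Z^n$ with $g(\xi)\neq0$ such that
$\Delta_F(\xi,s)$ is irreducible over $L$ of degree $M\geq d-1>1$. Its root
$F^*(\xi)$ does not lie in $L$, but it is a frequency by Proposition
\ref{prop2}. This contradiction proves Theorem \ref{th1}. \qed

\section{Recovering a nonsingular form from critical values}\label{sec6}

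Let $G$ be a nonsingular form of degree $d\geq3$ in $n$ variables, and let
$\Theta$ be the associated symmetric $d$-linear form. We recall three standard
facts.

\begin{enumerate}
\item[(a)] {\it The group of $A\in\GL_n(\C)$ with $G\circ A=G$ is finite.} An
element of its Lie algebra gives a syzygy with linear coefficients among the
$\partial_iG$. These form a regular sequence of degree $d-1\geq2$, so the
syzygy is zero.

\item[(b)] (Harrison \cite{Ha}.) The {\it centre} of $G$ is the set of matrices
$b$ such that $\Theta(bu,v,\dots)=\Theta(u,bv,\dots)$ identically. It is a
commutative algebra. Decompositions of $G$ into direct sums correspond to
systems of orthogonal idempotents of the centre. Consequently there is a unique
set of subspaces of $\Q^n$ which splits $G$ into indecomposable summands.

The complex centre has no non-zero nilpotent element. Otherwise it would
contain $b$ with $b^2=0$ and $v=bu\neq0$ for some $u$. Then
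$\Theta(v,\dots,v,w)=\Theta(u,b^2u,\dots,w)=0$ for all $w$, so $\nabla G(v)=0$,
which is impossible. Hence the matrices of the centre are simultaneously
diagonalizable over $\C$.

\item[(c)] {\it Suppose that $\Delta_G(\xi,s)$ has simple roots. A polynomial
of degree at most $d-1$ which vanishes at all critical points of
$\varphi^G_\xi$ is a linear combination of the $\partial_iG-\xi_i$ with
constant coefficients.} Indeed, the ideal of the $\partial_iG-\xi_i$ is radical
by point 3 of Lemma \ref{lem1}. The leading forms of these generators are a
regular sequence, so each element $p$ of the ideal can be written as
$\sum p_i(\partial_iG-\xi_i)$ with $\deg p_i\leq\deg p-(d-1)$. In particular,
no non-zero linear form vanishes at all the critical points, so they span
$\C^n$.
\end{enumerate}

The last step of the next proof recovers a form from its Jacobian ideal, an
idea familiar from generic Torelli theorems for hypersurfaces \cite{Do}.

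\begin{prop}\label{prop3}
Let $G$ and $G'$ be nonsingular forms of degree $d\geq3$ in $n$ variables.
There is an algebraic subset $Z\subsetneq\C^n$ with the following property. If
$\xi\in\Q^n\setminus Z$ and $\xi'\in\Q^n$ satisfy
$\Delta_G(\xi,s)=\Delta_{G'}(\xi',s)$, then $G'=G\circ A$ and $\xi'=A^t\xi$ for
some $A\in\GL_n(\Q)$.
\end{prop}

{\bf Proof of Proposition \ref{prop3}:}
Let $\mathcal I$ be the set of $A\in\GL_n(\C)$ with $G\circ A=G'$. It is finite
by (a). Let $X\subset\C^n\times\C^n$ be the algebraic set of pairs $(\xi,\xi')$
with $\Delta_G(\xi,s)=\Delta_{G'}(\xi',s)$. Let $X_0$ be an irreducible
component of $X$ which dominates the first factor. We claim that every point of
$X_0$ satisfies $\xi'=A^t\xi$ for some $A\in\mathcal I$.

It suffices to prove this at a general point of $X_0$. At such a point
$\Delta_G(\xi,s)$ has simple roots, and the first projection has a local
holomorphic section $\xi'=h(\xi)$ through the point. The critical points $y_j$
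of $\varphi^G_\xi$ and $y'_j$ of $\varphi^{G'}_{\xi'}$ are non-degenerate, so
they depend holomorphically on $\xi$ and $\xi'$ respectively. We number them so
that locally
\begin{equation}\label{samevalues}
\varphi^G_\xi\big(y_j(\xi)\big)=\varphi^{G'}_{h(\xi)}\big(y'_j(h(\xi))\big)
\qquad(1\leq j\leq(d-1)^n).
\end{equation}
Differentiating in $\xi$ gives $y_j=Ay'_j$ for all $j$, where $A=A(\xi)$ is the
transpose of the Jacobian matrix of $h$. The $y_j$ span $\C^n$, so $A$ is
invertible and $h$ is a local isomorphism. By \eqref{euler} and
\eqref{samevalues} we have $\xi\cdot y_j=\xi'\cdot y'_j$. The $y'_j$ span
$\C^n$, so $A^t\xi=\xi'$.

Fix $\xi$ and put $H=G\circ A$. Then $\nabla H(y'_j)=A^t\xi=\nabla G'(y'_j)$
for all $j$. By (c) there is a matrix $B$, depending only on $\xi$, such that
$\nabla(H-G')=B(\nabla G'-\xi')$. Homogeneity gives
$$\nabla(H-G')=B\nabla G',\qquad B\xi'=0.$$
The first equation shows that $B\Hess G'$ is symmetric, which means that $B^t$
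lies in the centre of $G'$. By (b), all such matrices $B$ are diagonal in one
basis, which depends only on $G'$. For a dense set of $\xi$, all coordinates of
$\xi'=h(\xi)$ in this basis are non-zero. For those $\xi$ the second equation
forces $B=0$, so $G\circ A(\xi)=G'$. By continuity this holds for all $\xi$ in
the neighbourhood. The claim follows.

If $A\in\mathcal I$ is not rational, then $\{\xi\in\Q^n\mid A^t\xi\in\Q^n\}$ is
a proper subspace of $\Q^n$. We take for $Z$ the Zariski closure of the union
of these subspaces and of the first projections of the non-dominant components
of $X$. \qed

\section{Proof of Theorem \ref{th2} and of Corollaries \ref{cor2} and
\ref{cor3}}\label{sec7}

\subsection{Linear independence}

Let $G$ be a nonsingular form of degree $d\geq 3$. We regard
$\Phi\in\cS(G)\otimes\C[y]$ as a function $\Phi(x,y)$, call it {\it invariant}
if $\Phi(Ax,Ay)=\Phi(x,y)$ for all $A\in\Aut(G)$, and put
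$$\theta(G,\Phi):=\sum_{x}\Phi(x,x)q^{G(x)}.$$

Given finitely many elements of $\cS(G)$, we can choose an integer $N\geq1$ and
finitely many rational linear hyperplanes, called {\it walls}, with two
properties. First, every cone $C$ used to express these elements is an
intersection of closed half-spaces bounded by walls. Second, every coset
$a+\Lambda$ used lies in $N^{-1}\Z^n$ and is stable under $N\Z^n$. The
components of the complement of the walls are the {\it chambers}. On each
chamber, a linear combination of the given elements agrees with an
$N\Z^n$-periodic function. It therefore lies in $\cS_0(G)$ if and only if it
vanishes on every chamber.

\begin{prop}\label{prop4}
Let $G_1,\dots,G_p$ be pairwise inequivalent nonsingular forms of degree
$d\geq3$. Suppose that $G_i$ has $n_i$ variables and that $n_1\geq n_i$ for all
$i$. Let $\Phi_i\in\cS(G_i)\otimes\C[y]$, where $\Phi_1$ is invariant and does
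not lie in $\cS_0(G_1)\otimes\C[y]$. Then $\sum_i\theta(G_i,\Phi_i)$ is not a
constant.
\end{prop}

{\bf Proof of Proposition \ref{prop4}:}
Write $G=G_1$ and $n=n_1$. Choose walls for each $\Phi_i$, and a common $N$.
Let $K_i$ be the union of the cones used in $\Phi_i$. For
$\psi\in C_c^\infty(\R^{n_i})$ put
$$J_i(\psi)=\sum_x\Phi_i(x,x)\,\psi(x/T)\,e\big(-TG_i(x/T)\big).$$
Suppose that $\sum_i\theta(G_i,\Phi_i)$ is a constant. Then for all $T>0$ and
all $\chi\in C_c^\infty((0,\infty))$ we have
\begin{equation}\label{testzero}
\sum_i\sum_x\Phi_i(x,x)\,\chi\big((d-1)G_i(x/T)\big)\,
e\big(-TG_i(x/T)\big)=0.
\end{equation}

{\it Step 1: choice of a frequency.}
There is a chamber $\Omega\subset K_1$ on which $\Phi_1$ agrees with a non-zero
function $\Phi^\Omega(x,y)$ that is $N\Z^n$-periodic in $x$. For
$\eta\in N^{-1}\Z^n$ put
$$\widehat\Phi(\eta,y)=N^{-n}\sum_{a\in N^{-1}\Z^n/N\Z^n}
\Phi^\Omega(a,y)\,e(-\eta\cdot a).$$
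This depends only on $\eta$ modulo $N\Z^n$. On some class $\xi_0+N\Z^n$ it is a
non-zero polynomial $W(y)$. Let $w$ be its degree and $W_w$ its leading form.

Since $\nabla G$ is dominant, $\nabla G(\Omega)$ contains a non-empty open
cone. By Lemma \ref{lem2} we can choose $\xi\in\xi_0+N\Z^n$ in this cone such
that
\begin{itemize}
\item $\Delta_G(\xi,s)$ is irreducible over $\Q$;
\item $\xi$ is outside the Zariski closure of $\nabla G(\{W_w=0\})$;
\item $\xi$ is outside the set $Z$ of Proposition \ref{prop3} for every pair
$(G,G_i)$ with $n_i=n$.
\end{itemize}
Take $y_0\in\Omega$ with $\nabla G(y_0)=\xi$, and put $c=(d-1)G(y_0)$. Then $c$
is positive and has degree $(d-1)^n$ over $\Q$, and $W_w(y_0)\neq0$. By point 3
of Lemma \ref{lem1}, $y_0$ is non-degenerate and is the only critical point of
$\varphi^G_\xi$ with value $c$.

\smallskip
{\it Step 2: points which do not contribute.}
Let $z$ lie in the compact set $\Sigma_i=K_i\cap\{(d-1)G_i=c\}$. Let $V$ be the
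intersection of the walls through $z$, with $V=\R^{n_i}$ if there are none.
Call $z$ {\it resonant} if $v\cdot\nabla G_i(z)\in\Z$ for all
$v\in V\cap N\Z^{n_i}$.

Suppose that this fails for some $v$. Take a small ball about $z$ which meets
only the walls through $z$, and on which $v\cdot\nabla G_i$ stays at a positive
distance from $\Z$. When $x/T$ lies in this ball, $\Phi_i(x,y)$ agrees with a
function which is invariant under $x\mapsto x+v$. For $\psi$ supported in the
ball, we split $J_i(\psi)$ into $O(T^{n_i})$ sums over progressions $x+\Z v$
and apply Poisson summation to each. None of the resulting phases has a
stationary point. Integration by parts gives
\begin{equation}\label{negligible}
J_i(\psi)=O(T^{-k})\quad\mbox{for every }k.
\end{equation}

{\it Step 3: the resonant points.}
Let $z\in\Sigma_i$ be resonant. Then $\nabla G_i(z)$ restricts to a rational
linear form $\xi'$ on the rational subspace $V$. The point $z\in V$ is a
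critical point of $\xi'-G_i|_V$, and the critical value is $c$ by Euler's
identity. Lemma \ref{lem3} gives $(d-1)^n\leq(d-1)^{\dim V}$. Hence $n_i=n$,
$V=\R^n$, and $\xi'=\nabla G_i(z)\in\Q^n$.

The monic polynomial $\Delta_{G_i}(\xi',s)\in\Q[s]$ has degree $(d-1)^n$ and
vanishes at $c$, so it equals $\Delta_G(\xi,s)$. By Proposition \ref{prop3},
$G_i=G\circ A$ and $\xi'=A^t\xi$ with $A\in\GL_n(\Q)$. Thus $i=1$ and
$A\in\Aut(G)$. Moreover $\nabla G(Az)=\xi$ and $(d-1)G(Az)=c$, so $Az=y_0$. All
resonant points therefore lie in the $\Aut(G)$-orbit of $y_0$.

\smallskip
{\it Step 4: the main term.}
Let $A_1^{-1}y_0,\dots,A_m^{-1}y_0$ be the distinct points of this orbit. Take
a smooth $\psi_0$ which equals $1$ near $y_0$ and is supported in a small ball
in $\Omega$. Then $1-\sum_l\psi_0\circ A_l$ vanishes near the orbit. Take
$\chi$ with $\chi(c)=1$ and support sufficiently close to $c$, and put
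$\psi=\psi_0\cdot\chi((d-1)G)$. By compactness, a partition of unity and
\eqref{negligible}, the left-hand side of \eqref{testzero} equals
$\sum_lJ_1(\psi\circ A_l)+O(T^{-k})$. The invariance of $\Phi_1$ gives
$J_1(\psi\circ A_l)=J_1(\psi)$. Hence $J_1(\psi)=O(T^{-k})$ for every $k$.

On the other hand, Poisson summation gives
$$J_1(\psi)=\sum_{\eta\in N^{-1}\Z^n}T^n\int\widehat\Phi(\eta,Ty)\,\psi(y)\,
e(T\varphi^G_\eta(y))\,dy.$$
If the ball is small enough, the only stationary point in the support of $\psi$
is $y_0$, and it occurs for $\eta=\xi$. The method of stationary phase yields
$$|J_1(\psi)|\sim T^{w+n/2}\,|W_w(y_0)|\,|\det\Hess G(y_0)|^{-1/2}
\qquad(T\to\infty).$$
This is a contradiction. \qed

\subsection{Differential independence}

{\bf Proof of Theorem \ref{th2}:}
We may assume that the sets $B_i$ are finite. Suppose that a non-zero
polynomial $P$ over $\C$ vanishes at the series
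$\delta^j\theta(F_i,f)=\theta(F_i,f\otimes F_i^j)$.

Let $V_i\subset\cS(F_i)\otimes\C[y]$ be the space with basis $f\otimes F_i^j$
$(f\in B_i,\ j\in\N_0)$. Its elements are invariant. We regard $P$ as an
element of the symmetric algebra of $V_1\oplus\dots\oplus V_r$. For
$k=(k_1,\dots,k_r)\in\N_0^r\setminus\{0\}$, put
$$G_k=F_1^{\oplus k_1}\oplus\dots\oplus F_r^{\oplus k_r}.$$
The part of $P$ of multidegree $k$ corresponds to a tensor
$$\Phi_k\in V_1^{\otimes k_1}\otimes\dots\otimes V_r^{\otimes k_r}
\subset\cS(G_k)\otimes\C[y]$$
which is symmetric in each group of $k_i$ factors. The relation says that
$\sum_k\theta(G_k,\Phi_k)$ is a constant, and some $\Phi_k$ is non-zero.

The forms $G_k$ are nonsingular. By (b) of Section \ref{sec6} they are pairwise
inequivalent, and $\Aut(G_k)$ is generated by the automorphisms of the summands
and the permutations of equal summands. Hence each $\Phi_k$ is invariant.

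Choose walls for each $B_i$. The functions in $B_i$ remain linearly independent
on the union of the chambers. So their tensor products are linearly independent
on the union of the products of chambers, and hence modulo $\cS_0(G_k)$. Thus a
non-zero $\Phi_k$ does not lie in $\cS_0(G_k)\otimes\C[y]$.

Now apply Proposition \ref{prop4} to the $G_k$ with $\Phi_k\neq0$, listing
first one with the largest number of variables. We obtain a contradiction. \qed

\medskip
{\bf Proof of Corollary \ref{cor2}:}
Let $f_i$ be the average over $\Aut(F_i)$ of the characteristic function of
$\N_0^{n_i}$. It is invariant and positive on $\N_0^{n_i}$, so
$f_i\notin\cS_0(F_i)$. Apply Theorem \ref{th2} with $B_i=\{f_i\}$. \qed

\medskip
{\bf Proof of Corollary \ref{cor3}:}
Choose one form $F$ in each equivalence class of indecomposable nonsingular
positive definite forms of degree $d$. For each such $F$, choose a basis of the
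$\Aut(F)$-invariant periodic functions. No non-zero periodic function lies in
$\cS_0(F)$. By Theorem \ref{th2}, the resulting family $\mathcal F$ of series
is differentially independent.

By the first two identities in \eqref{evident}, every series attached to an
indecomposable form lies in the linear span of $\mathcal F$. This proves point
1.

A periodic function on $\Q^{n+n'}$ is a finite sum of tensor products of
periodic functions on $\Q^n$ and $\Q^{n'}$. So the identities \eqref{evident}
suffice to express each of our series as a polynomial in $\mathcal F$. Since
$\mathcal F$ satisfies no relation, point 2 follows. \qed

\section{Examples}\label{sec8}

{\bf Example 1:}
Let $F_\lambda=x^3+y^3+z^3+\lambda xyz$, where $\lambda\geq7$ is an integer.
The curve $F_\lambda=0$ is smooth, with $j$-invariant
$-\lambda^3(\lambda^3-216)^3/(\lambda^3+27)^3$. These numbers are distinct and
non-zero, whereas a decomposable nonsingular ternary cubic has $j=0$. By
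Corollary \ref{cor2}, the series
$$\sum_{x,y,z\geq0}q^{x^3+y^3+z^3+\lambda xyz}\qquad(\lambda=7,8,9,\dots)$$
are differentially independent.

\medskip
{\bf Example 2:}
Let $F$ be an indecomposable nonsingular positive definite integral form of
degree $d\geq4$. The series $\theta_F(q^k)=\theta_{kF}(q)$ $(k\geq 1)$ are
linearly independent, since their first non-constant terms have distinct
exponents. By Corollary \ref{cor3} they are differentially independent. In
particular $\theta_F$ satisfies no modular equation. In the same way, the
quartic analogues
$$\sum_{m\in\Z}q^{(m+1/2)^4},\qquad\sum_{m\in\Z}q^{m^4},\qquad
\sum_{m\in\Z}(-1)^mq^{m^4}$$
of Jacobi's three theta constants are differentially independent.

\medskip
{\bf Example 3:}
The classical product formulas give
$$\sum_{m,n\in\Z}(-1)^nq^{(4m+1)^2+8n^2}
=q\prod_{k\geq1}(1-q^{8k})(1-q^{16k})
=\sum_{m,n\in\Z}(-1)^{m+n}q^{(4m+1)^2+16n^2}.$$
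Replacing every exponent in the two sums by its square, we obtain one non-zero
series which is attached, with periodic weights, to both of the inequivalent
singular quartic forms $(x^2+8y^2)^2$ and $(x^2+16y^2)^2$. By Proposition
\ref{prop4} this cannot happen for nonsingular forms.

\end{document}
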